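# Integrable algebraic dual billiards and Tabachnikov's conjecture

Claude

*Autonomous unpublished manuscript*

**Abstract.** Tabachnikov conjectured that a dual billiard on an oval, foliated near the oval by invariant curves, is defined by a pencil of conics. We prove this for all area-preserving algebraic dual billiards, with no regularity assumption on the foliation. This gives the Birkhoff conjecture for algebraic ovals, for inner and outer billiards, in all three geometries of constant curvature. We also classify the algebraic billiards that are analytically linearizable near a single boundary point. Glutsyuk's rationally integrable examples correspond exactly to the discrete groups of orientation-preserving plane motions with quotient of genus zero. There are exactly two further examples, both on cubics.

## 1. Introduction

A *dual billiard* is a plane curve $\gamma$ with a nontrivial projective involution $\sigma_x$ of each tangent line, fixing the tangency point $x$. The intersection of the tangents at $x_0,x_1$ is sent by $\sigma_{x_1}$ to the intersection of the tangents at $x_1,x_2$. This defines the billiard map $F(x_0,x_1)=(x_1,x_2)$. Equivalently, the dual curve $\Gamma$ carries a *projective billiard* [T1]: at each point there is an involution of the pencil of lines that fixes the tangent.

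Inner and outer billiards in the Euclidean plane, on the sphere and in the hyperbolic plane are special cases. We call these six *classical*.

An *oval* is a closed convex curve with nonvanishing curvature. An *invariant circle* is an $F$-invariant graph $x_1=G(x_0)$ of an orientation-preserving circle homeomorphism. Closed convex invariant curves around $\gamma$, or convex caustics inside $\Gamma$, give invariant circles.

**Conjecture** (Tabachnikov [T2]; see [G2, G3]). If a one-sided neighbourhood of the oval $\gamma$ is foliated by closed convex invariant curves, then $\gamma$ and the leaves are conics of one pencil.

### Previous results

- Polynomially integrable billiards are conics. This is due to Bialy–Mironov and Glutsyuk [BM, G1] for inner billiards, and to Glutsyuk–Shustin [GS] for Euclidean outer billiards.
- Glutsyuk [G2] proved the conjecture when the foliation has a *rational* first integral. He classified the germs with such an integral: pencils, and a list of exotic billiards on a conic. In [G3] he showed that their invariant curves are rational or elliptic. The case of an algebraic integral is Problem 4.5(ii) of [BMMT].
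- Bialy [B] treated inner billiards in constant curvature and Euclidean outer billiards when the *whole* phase space is foliated. Kaloshin–Sorrentino [KS] and Koval [K] treated Euclidean tables close to ellipses.
- Two preprints of OpenAI [O] give a proof of the near-boundary Birkhoff conjecture for smooth Euclidean inner billiards.

To my knowledge, for the other five classical billiards the conjecture was open even for algebraic ovals.

### New results

Call an analytic dual billiard *algebraic* if $\gamma$ lies on an algebraic curve and $\sigma_x$ is an algebraic, possibly multivalued, function of $x$. Degrees and complex singularities are unrestricted. A classical billiard on an algebraic oval is algebraic, and such ovals are $C^\infty$-dense.

Call a billiard *conservative* if $\det DF^q=1$ on every $q$-periodic orbit close to $\gamma$. This holds if $F$ preserves an area form. So it holds for the classical billiards, and for every dual billiard on a conic [T1, G3].

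**Theorem A.** Consider a conservative algebraic dual billiard on an oval $\gamma$. Assume one of the following.

- **(F)** Every point in a one-sided neighbourhood of $\gamma$ lies on an invariant circle.
- **(R)** For every sufficiently small rational $\tau>0$ there is an invariant circle of rotation number $\tau$ consisting of periodic points.

Then $\gamma$ is a conic, the billiard is defined by a pencil of conics, and all invariant circles near $\gamma$ belong to that pencil.

The invariant curves are not assumed algebraic, or even smooth. Since $\gamma$ and one other leaf determine $\sigma$, the theorem includes the conservative case of [BMMT, Problem 4.5(ii)].

The second result is local. A germ of analytic billiard is *linearizable* if, near a point of the diagonal $x_0=x_1$, the map $F$ is holomorphically conjugate to
$$T(\theta,t)=(\theta+t,t).$$
A billiard is determined by its curve and its Lazutkin parameter $\theta$ (see §2).

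**Theorem B.** A germ of algebraic projective billiard is linearizable if and only if, up to a complex projective transformation, it appears in this table.

| Curve $\Gamma(z)$ | $d\theta/dz$ | Type in [G2, G3] |
|---|---|---|
| $[1:z:z^2]$ | $P(z)^{-1/2}$, $P\ne0$, $\deg P\le4$ | pencil |
| $[1:z:z^2]$ | $z^{1/\kappa-1}$, $\kappa=3,4,5,\dots$ | 2a |
| $[1:z:z^2]$ | $z^{-3/4}(z-1)^{-1/2}$ | 2b |
| $[1:z:z^2]$ | $(z^3-1)^{-2/3}$ | 2c |
| $[1:z:z^2]$ | $z^{-2/3}(z-1)^{-1/2}$ | 2d |
| $[1:z:z^3]$ | $z^{-2/3}$ | new |
| $[z:z^2:z^3-1]$ | $(z^3-1)^{-2/3}$ | new |

In every row, $z(\theta)$ is the quotient map of $\mathbb C$ by a discrete group of motions. The two cubic examples have algebraic first integrals. Thus Glutsyuk's theorem that a rationally integrable germ is a conic does not extend to algebraic integrals.

**Corollary C.**

1. A classical billiard on an algebraic oval satisfying (F) or (R) is bounded by a conic.
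2. Suppose a classical billiard on an algebraic arc of nonzero curvature has a nonconstant meromorphic first integral near one point of the diagonal. Then the arc lies on a conic.
3. An algebraic dual billiard on a conic with such a local integral is on Glutsyuk's list. In particular, it has a rational integral.

Part 2 needs no closed curve, and appears to be new even for Euclidean inner billiards. Its $C^\infty$ analogue is false [G4].

We do not prove the conjecture for transcendental or non-conservative billiards.

### Method

Linearizability gives a parametrization $x(\theta,t)$ of the orbits. We prove that the two ends of a long orbit determine its middle *rationally* (§3). This forces the domain of $x$ in the $\theta$-plane to be convex, and then to be all of $\mathbb C$ (§4). Ramification counts finish the classification (§§5–6). A Newton scheme derives linearizability from (F) or (R) (§7).

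Two ideas come from the strategy of [O]: using values and first derivatives at resonances in a Newton scheme, and recovering the middle of a chain from its ends. No result of [O] is used.

## 2. Preliminaries

We work with the projective billiard on $\Gamma=(\xi,\eta)$, written in an affine chart. Primes on $\eta$ denote $d/d\xi$. Give the line of slope $m$ through $\Gamma(x)$ the coordinate $u=1/(m-\eta'(x))$. The reflection has the form $u\mapsto\varphi(x)-u$. Let $U(x,\tilde x)$ be the coordinate of the chord from $\Gamma(x)$ to $\Gamma(\tilde x)$. Orbits satisfy
$$U(x_k,x_{k-1})+U(x_k,x_{k+1})=\varphi(x_k).\tag{2.1}$$

For an algebraic billiard, let $\Sigma$ be the compact Riemann surface with function field $\mathbb C(\xi,\eta,\varphi)$. Let $\Sigma^\circ$ be the cofinite subset where $\xi$ is a finite local coordinate, $\eta$ and $\varphi$ are finite, and $\eta''\neq0$.

Near a point of $\Sigma^\circ$, relation (2.1) makes $x_{k+1}-x_k$ the image of $x_{k-1}-x_k$ under a nontrivial holomorphic involution fixing $0$. Hence, in any local coordinate,
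$$x_{k+1}-x_k=y+\alpha(x_k)y^2+\alpha(x_k)^2y^3+O(y^4),\qquad y=x_k-x_{k-1}.\tag{2.2}$$

A *Lazutkin parameter* is a coordinate in which $\alpha=0$. Its inverse $X(\theta)$ solves $X''=\alpha(X)X'^2$, so it is unique up to affine maps. In such a coordinate, consecutive steps satisfy
$$y_{k+1}=y_k+O(y_k^4).\tag{2.3}$$
In the coordinate $\xi$, expanding (2.1) gives
$$\varphi=-\frac{2\alpha}{\eta''}-\frac{4\eta'''}{3\eta''^2}.\tag{2.4}$$
So the curve and the Lazutkin parameter determine the billiard.

If $F$ is linearizable, write $x_0=x(\theta,t)$ in linearizing coordinates. Then $x_k=x(\theta+kt,t)$ satisfies (2.1). By (2.2), $X(\theta)=x(\theta,0)$ is the inverse of a Lazutkin parameter.

**Lemma 2.1.** Suppose $F$ preserves a nonzero meromorphic 2-form $\omega$ and a nonconstant meromorphic function $R$ near a diagonal point. Then $F$ is linearizable near a generic nearby diagonal point.

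*Proof.* Replacing $R$ by $1/R$ if necessary, assume it is holomorphic there. To first order in $y$, invariance shows that $R$ is constant on the diagonal. So a root $r$ of $R-\mathrm{const}$ is an invariant coordinate vanishing on the diagonal.

For some integer $i$, the invariant form $r^i\omega$ is holomorphic and nonvanishing. Write it as $d\theta\wedge dr$. Then $F(\theta,r)=(\theta+t(r),r)$, and $t$ has a simple zero at $0$ by (2.2). ∎

## 3. The ends of a chain determine its middle

This section applies to every algebraic billiard, integrable or not.

Fix a generic $x_*\in\Sigma^\circ$. Regard $x_k=x_0\circ F^k$, for $k\in\mathbb Z$, as points of $\Sigma$ over the field of meromorphic germs at $(x_*,x_*)$. Let $L=\mathbb C(x_k:k\in\mathbb Z)$, and let $K$ be its algebraic closure. Let $\ell_k$ be the line through $\Gamma(x_k)$ and $\Gamma(x_{k+1})$. The field $L$ is algebraic over $\mathbb C(\ell_0)$.

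A *generic chain* is the image of $(x_k)$ under a $\mathbb C$-embedding $L\to K$. Every such embedding extends to an automorphism of $K$. Shifts and reversals of generic chains are generic, because $F$ and the swap $J(x_0,x_1)=(x_1,x_0)$ act on germs, with $x_k\circ J=x_{1-k}$.

**Lemma 3.1.** Two generic chains that differ in only finitely many places are equal.

*Proof.* Suppose not. We may assume that the chains are $c=(x_k)$ and $c'$, that they agree outside $[1,n]$, and that $z:=c'_1\ne x_1$. Both have the line $\ell_0$, since it is the reflection of $\ell_{-1}$ at $x_0$. Thus $\Gamma(z)\in\ell_0$ and $\Gamma(z)\neq\Gamma(x_0)$.

*Case 1: $\Gamma(z)\neq\Gamma(x_1)$.* Away from its tangency point, the generic tangent line at $x_*$ meets the curve transversally, at points over which $\Sigma$ is unramified. Therefore $z$ is a holomorphic function of $\ell_0$ near that tangent line, and $J$ fixes $z$. So $J$ also fixes the reflection $\ell'_1$ of $\ell_0$ at $z$. It sends $\ell_k$ to $\ell_{-k}$.

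Let $Y_k$ be the irreducible complex variety with generic point $(\ell_0,\ell_k)$. Applying $J$ gives $Y_{-k}=Y_k$.

For large $k$, the lines $\ell_{\pm k}$ belong to the generic chain $c'$. Hence $(\ell'_1,\ell_k)$ is a generic point of $Y_{k-1}$, and $(\ell'_1,\ell_{-k})$ is a generic point of $Y_{k+1}$. But $J$ exchanges these two points. So $Y_{k-1}=Y_{k+1}$ for all large $k$.

It follows that $\ell_k,\ell_{k+2},\ell_{k+4},\dots$ are conjugate over $\mathbb C(\ell_0)$. They are algebraic over this field, and distinct by (2.2). This is impossible.

*Case 2: $\Gamma(z)=\Gamma(x_1)$.* By the definition of $\Sigma$, we have $\Delta=\varphi(z)-\varphi(x_1)\ne0$.

Expansion in $y=\xi(x_1)-\xi(x_0)$ embeds $L$ in $\mathbb C(x_1)((y))$. So $\mathbb C(x_1)$ is algebraically closed in $L$, and $L$ is linearly disjoint from $\mathbb C(x_1,z)$ over $\mathbb C(x_1)$. Consequently, for any generic chain $e$ with $e_1=x_1$, some automorphism of $K$ sends $c$ to $e$ and fixes $z$. Applying it to $c'$ gives the following move.

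(i) Any generic chain with entry $x_1$ at index $1$ can be changed, inside $[1,n]$, into a generic chain with entry $z$ there.

Exchange the roles of $c$ and $c'$, and reverse chains about the index $1$. This gives a second move.

(ii) Any generic chain with entry $z$ at index $1$ can be changed, inside $[2-n,1]$, into a generic chain with entry $x_1$ there.

Move (i) keeps the incoming line at index $1$. By (2.1), it adds $\Delta$ to the coordinate $u$ of the outgoing line. Move (ii) keeps the outgoing line. Alternating the moves therefore gives infinitely many generic chains equal to $c$ outside $[2-n,n]$. But there are only finitely many such chains, since the entries inside are algebraic over those outside. ∎

**Proposition 3.2.** There is an $M$ such that, for every $n\ge2M$, all of $x_0,\dots,x_n$ are rational functions of
$$x_0,\dots,x_M,\quad x_{n-M},\dots,x_n.$$

*Proof.* The degrees $[\mathbb C(x_{-m},\dots,x_1):\mathbb C(x_{-m},\dots,x_0)]$ are finite and nonincreasing for $m\geq1$. So they are constant for $m\ge M$, for some $M$. (This is the limit degree of difference algebra.)

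Hence the relations of $x_{k+1}$ over all preceding entries are generated by its relations over the preceding $M+1$ entries. By induction, a sequence is a generic chain as soon as each block of $M+2$ consecutive entries is a block of a generic chain.

Take an embedding of $\mathbb C(x_0,\dots,x_n)$ into $K$ that fixes the displayed entries. Replace $x_0,\dots,x_n$ by their images, and keep all other $x_k$. By the block criterion the result is generic. By Lemma 3.1, the embedding is the identity. The extension is finite and separable, so it is trivial. ∎

## 4. The Lazutkin parameter is complete

Assume now that the algebraic billiard is linearizable. Continue the germ $x(\theta,t)$, as a meromorphic map to $\Sigma$, along all possible paths in the line $t=0$. The resulting germs form a connected unramified Riemann domain $\Omega$ over the $\theta$-plane. Relation (2.1) persists, and $X=x(\cdot,0)$ is a holomorphic map $\Omega\to\Sigma$.

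We use a theorem of E. E. Levi [S, Ch. 1]. Let a function be meromorphic near $\{\theta_c\}\times\{|t|<\varepsilon\}$. Let $\varrho(t)$ be the supremum of the radii $r$ for which it extends meromorphically to a neighbourhood of $\{|\theta-\theta_c|\le r\}\times\{t\}$. Then $\log\varrho$ is superharmonic or identically $+\infty$.

**Lemma 4.1.** Let $x$ be meromorphic near $D\times\{0\}$, where $D$ is an open disc, and let $\theta_1\in\partial D$. Suppose $x$ extends meromorphically to $\{|\theta-\theta_1|<r\}\times\Lambda$, where $\Lambda$ is a small open sector with vertex $0$. Then $x$ extends meromorphically near $(\theta_1,0)$.

*Proof.* Take $\theta_c\in D$ on the radius to $\theta_1$, at a small distance $\delta$ from $\theta_1$. On a sufficiently small circle about $t=0$ we have $\varrho\ge\delta/2$. On a fixed fraction $\nu>0$ of that circle we have $\varrho\ge r/2$. Therefore
$$\varrho(0)\ge(\delta/2)^{1-\nu}(r/2)^\nu.$$
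This exceeds $\delta$ when $\delta$ is small. ∎

**Lemma 4.2.** Suppose $X$ continues to a disc $D$ as an inverse Lazutkin chart with values in $\Sigma^\circ$. If $x$ is defined at the centre of $D$, then it extends near $D\times\{0\}$.

*Proof.* Let $D'$ be the largest concentric disc to which $x$ extends. Suppose $D'\neq D$, and let $\theta_1\in\partial D'$. Choose a small disc $B\Subset D'$ such that $x$ is holomorphic near $\overline B\times\{0\}$.

Use $\theta$ as the coordinate on $\Sigma$. For $\theta\in B$, the orbit starts with $x_0=\theta+O(t)$ and step $t+O(t^2)$. By (2.3), we have $x_k=\theta+kt+O(t)$ as long as $\theta+kt$ stays in a fixed compact subdisc of $D$.

Thus setting $x(\theta+kt,t)=x_k$ extends $x$ along the tube swept by $B$ in the direction $t$. The definition is consistent because $B$ is convex. For $t$ in a suitable sector, this tube contains a fixed disc about $\theta_1$. Lemma 4.1 now extends $x$ across every point of $\partial D'$, a contradiction. ∎

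**Lemma 4.3.** Suppose $x$ is meromorphic near $(\triangle\setminus I)\times\{0\}$, where $\triangle$ is a closed triangle and $I$ is one of its open sides. Then $x$ extends near $\triangle\times\{0\}$.

*Proof.* Let $\theta_1\in I$, and let $\theta_-,\theta_+$ be the endpoints of $I$. Choose $r$ so small that $x$ is meromorphic for $|\theta-\theta_\pm|<4r$ and small $t$.

Let $t$ lie in a small narrow sector about the direction $\theta_+-\theta_-$. Locally in $t$, choose integers $i<0<j$ such that $\theta_1+it$ and $\theta_1+jt$ are within $r$ of $\theta_-$ and $\theta_+$ respectively. Proposition 3.2 provides a rational map $\mathcal R$ for the formula
$$x(\theta,t)=\mathcal R\big(x(\theta+kt,t):\ k\in[i,i+M]\cup[j-M,j]\big).\tag{4.1}$$

Take $\theta$ in a small fixed disc inside $\triangle$, close to $\theta_1$. If the sector is narrow enough, the segment $[\theta+it,\theta+jt]$ lies in a fixed compact subset of the known domain. Shrinking $t$ with $i,j$ fixed deforms the chain to the near-diagonal chain of §3. So (4.1) holds for these $\theta$, and its denominators do not vanish identically.

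The right side of (4.1) is meromorphic for $|\theta-\theta_1|<r$. The extensions obtained from different $i,j$ agree, by the identity theorem. Now apply Lemma 4.1. ∎

**Proposition 4.4.** We have $\Omega=\mathbb C$. There is a discrete group $\mathcal G$ of orientation-preserving isometries such that $X$ identifies $\mathbb C/\mathcal G$ with a cofinite subset of $\Sigma$.

*Proof.* Suppose consecutive segments $[\theta_0,\theta_1]$ and $[\theta_1,\theta_2]$ lift to $\Omega$. Move a point $\theta$ from $\theta_1$ to $\theta_2$. The condition that the triangle $\theta_0\theta_1\theta$ lifts is open, and it is closed by Lemma 4.3. So $[\theta_0,\theta_2]$ lifts with the same endpoints. Hence any two points of $\Omega$ are joined by a segment, and $\Omega$ is a convex domain in $\mathbb C$.

Put $\Omega^\circ=X^{-1}(\Sigma^\circ)$. Its complement in $\Omega$ is discrete. The local inverses of $X$ on $\Omega^\circ$ are Lazutkin charts. By Lemma 4.2, their continuations along paths in $\Sigma^\circ$ take values in $\Omega^\circ$. So $\Omega^\circ\to\Sigma^\circ$ is a covering. Any two local inverses differ by an affine map. The covering is therefore regular, with deck group $\mathcal G\subset\mathrm{Aff}(\mathbb C)$. This group preserves $\Omega$ and $X$.

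Suppose $\Omega\ne\mathbb C$. Then $\Omega$ is conformally a disc, and $\mathcal G$ is a solvable Fuchsian group. Such a group is cyclic or infinite dihedral, so $\Omega/\mathcal G$ is a disc, a punctured disc or an annulus. This gives a nonconstant bounded holomorphic function on $\Sigma^\circ$, which is impossible.

So $\Omega=\mathbb C$. An element of $\mathcal G$ with a fixed point has finite order, since it preserves the nonconstant map $X$. Hence $\mathcal G$ consists of isometries. ∎

The possible groups, with their cone orders in parentheses, are:

- the finite groups $\mathbb Z_\kappa$, $\kappa\geq1$;
- the groups $\mathbb Z$, of type $(\infty,\infty)$, and $\mathbb Z\rtimes\mathbb Z_2$, of type $(2,2,\infty)$;
- lattices;
- the groups $(2,2,2,2)$, $(2,4,4)$, $(3,3,3)$ and $(2,3,6)$.

## 5. Flexes and cusps

At $p\in\Sigma$, choose projective coordinates in which $\Gamma=(z^a+\cdots,\ z^b+\cdots)$ with $1\le a<b$. Call $(a,b)$ the *type* of $p$.

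**Proposition 5.1.** Let $X$ have local degree $\kappa$ at $\theta_0$. Then either $X(\theta_0)$ has type $(1,2)$, or it has type $(1,3)$ and $\kappa=3$.

*Proof.* **Step 1: the scaling limit.** Take $\theta_0=0$. Then $z=w^\kappa$ is a local coordinate on $\Sigma$, where $w$ is the Lazutkin parameter. Rescale $w$, $\xi$, $\eta$ by $\lambda$, $\lambda^{\kappa a}$, $\lambda^{\kappa b}$. By (2.4), as $\lambda\to0$ the billiard converges, locally uniformly on $w\neq0$, to the billiard on $(z^a,z^b)$ with Lazutkin parameter $w$. In particular (2.3) holds in the uniform form
$$y_{k+1}=y_k+O(|y_k|^4/|w_k|^3)\qquad\text{for } |y_k|\le c|w_k|.$$

Let $t>0$ be small. Follow the orbit $x(\theta_k,t)$, with $\theta_k=\theta+kt$ real, starting near a fixed small negative number. Induction gives
$$y_k=t+O(t^2+t^3/\theta_k^2),\qquad w_k=\theta_k+O(t),$$
as long as $\theta_k\le-Ct$, with $C$ large. Thus $z(x(st,t))=t^\kappa(s+O(1))^\kappa$ for $s\le-C$.

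Since $x$ is a meromorphic germ at $(0,0)$, taking initial homogeneous parts shows that
$$\zeta(s)=\lim_{t\to0}t^{-\kappa}z(x(st,t))$$
is a rational function, with $\zeta(s)\sim s^\kappa$ at infinity.

Let $d=\gcd(a,b)$. From now on, let $a,b$ denote the exponents divided by $d$. Put $Z=\zeta^d$ and $\rho(s)=Z(s+1)/Z(s)$. In the limit, (2.1) becomes
$$g(\rho(s))+g(1/\rho(s-1))=C_0,\tag{5.1}$$
where $C_0$ is a constant and
$$g(\rho)=\frac{\rho^a-1}{D(\rho)},\qquad D(\rho)=a(\rho^b-1)-b(\rho^a-1).$$

**Step 2: the function $g$.** We have $D'=ab\rho^{a-1}(\rho^{b-a}-1)$. So $D$ has a double root at $1$, and a set $\Pi$ of $b-2$ simple roots. The poles of $g$ are simple and form the set $\{1\}\cup\Pi$. Also
$$g'(\rho)=-a\rho^{a+b-1}D(1/\rho)/D(\rho)^2.$$
Thus $g$ has local degree $a$ at $0$, degree $b-a$ at $\infty$, degree $2$ on $\Pi^{-1}$, and degree $1$ elsewhere. Since the poles are simple, $\Pi\cap\Pi^{-1}=\varnothing$.

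**Step 3: a ramification identity.** Put $\beta(s)=g(\rho(s))$, so that $\beta(s+1)=C_0-g(1/\rho(s))$. Let $e(s)$ be the local degree of $\rho$ at $s\in\mathbb C$. Let $E(s)$ be the local degree of $\beta$ at $s$, doubled if $s$ is a pole of $\beta$. Step 2 gives the following values.

| $\rho(s)$ | $E(s)$ | $E(s+1)$ |
|---|---|---|
| $0$ | $a\,e(s)$ | $(b-a)\,e(s)$ |
| $\infty$ | $(b-a)\,e(s)$ | $a\,e(s)$ |
| in $\{1\}\cup\Pi\cup\Pi^{-1}$ | $2e(s)$ | $2e(s)$ |
| otherwise | $e(s)$ | $e(s)$ |

In all cases $E(s+1)-E(s)=(b-2a)\operatorname{ord}_s\rho$. For large $|s|$ we have $E(s)=1$. Therefore
$$E(s)=1+(b-2a)\operatorname{ord}_sZ.\tag{5.2}$$

The function $Z$ has a zero, and $E\geq1$. So $b\ge2a$.

Choose $s$ with $\operatorname{ord}_sZ=0\neq\operatorname{ord}_{s+1}Z$. Then $E(s)=1$. By the table, $e(s)=1$, and $a=1$ or $b-a=1$. Since $d$ divides $e(s)$ and $b\ge2a$, we obtain $d=a=1$.

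**Step 4: the value of $b$.** By Riemann–Hurwitz, a nonconstant rational function has at most three totally ramified values, that is, values with only multiple preimages.

Suppose $b\ge4$. Then (5.2) excludes $E(s)=2$. So all $2(b-2)\ge4$ points of $\Pi\cup\Pi^{-1}$ are totally ramified values of $\rho$. This is impossible.

Suppose $b=3$. Then $g=1/((\rho-1)(\rho+2))$, which has degree $2$ and critical values $0$ and $-4/9$. So $\beta$ is totally ramified over $0$, $-4/9$, $C_0$ and $C_0+4/9$. Two of these must coincide, which gives $C_0\in\{0,-4/9,-8/9\}$. Letting $s\to\infty$ in (5.1) gives
$$C_0=-\frac59+\frac1{3\kappa}.$$
Since $\kappa$ is a positive integer, $\kappa=3$. ∎

## 6. Proof of Theorem B

The Wronskian of the homogeneous coordinates of $\Gamma$ vanishes to order $a+b-3$ at a point of type $(a,b)$. If $n=\deg\Gamma^*\mathcal O(1)$, Plücker's formula reads
$$\sum_{p\in\Sigma}(a_p+b_p-3)=3n+6(\operatorname{genus}\Sigma-1).$$

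**Compact quotient.** Here $\Sigma=\mathbb C/\mathcal G$. By Proposition 5.1, the left side is at most the number of cone points of order $3$. This excludes tori.

On the sphere, either $n=2$, or $n=3$ and $\mathcal G=(3,3,3)$ with a flex at each cone point. A three-dimensional space of cubic polynomials is determined by its Wronskian. Placing the flexes at $z^3=1$ therefore gives $[z:z^2:z^3-1]$.

**Noncompact quotient.** Here $\mathbb C/\mathcal G$ is $\mathbb C$ or $\mathbb C^*$, and $\Gamma$ is given by three polynomials in $z$. By Proposition 5.1, their Wronskian is a monomial.

The order of the Wronskian at $0$ is the sum of the three vanishing orders occurring in their span, minus $3$. Its degree is the sum of the three degrees occurring there, minus $3$. These numbers are equal, which forces the span to have a basis of monomials.

If $\mathcal G\neq\mathbb Z$, then $z=0$ is a value of $X$. So the curve is $[1:z:z^2]$, or it is $[1:z:z^3]$ with $\mathcal G=\mathbb Z_3$.

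**The case $\mathcal G=\mathbb Z$.** Now $\Gamma=(z^a,z^b)$ and $z=e^w$, where $w$ is a Lazutkin parameter. The billiard commutes with translations of $w$. Hence
$$F(w,y)=(w+y,h(y)),\qquad h(y)=y+O(y^4).$$
If $h$ is the identity, then $g(\rho)+g(1/\rho)$ is constant. Comparing poles gives $\Pi=\Pi^{-1}$. So $\Pi$ is empty and the curve is a conic.

Suppose $h$ is not the identity. The map $F$ is the time-one map of the holomorphic vector field $t\partial_\theta$. As a formal series in $y$, this field equals $\log F^*$, so it is translation invariant. Write it as
$$v_1(y)\partial_w+v_2(y)\partial_y,\qquad v_2=cy^{j+1}+\cdots,\quad c\ne0,\quad j\ge3.$$
It has integral curves $(w(s),y(s))$ with $y(s)\sim c's^{-1/j}$, defined for $|s|>R$ and $|\arg s|<3\pi$. We may add an arbitrary constant to $w$. The points $z(s+k)=e^{w(s+k)}$ then form a two-parameter family of orbits.

Apply Proposition 3.2 to the indices $-N\le k\le N$, for large $N$. At the two ends, use the branches with argument near $\pi$ and near $0$. This continues $z(s)$ meromorphically from $\operatorname{Im}s>R$ to the disc $|s|<N/2$. So $e^{y(s)}=z(s+1)/z(s)$ is single-valued on $\mathbb C$. This contradicts $y\sim c's^{-1/j}$.

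In all cases $d\theta$ is a constant multiple of $\prod(z-z_i)^{1/\kappa_i-1}dz$. The product runs over the finite cone points and punctures, with $\kappa_i=\infty$ at punctures. This gives the table.

**Converse for conics.** Consider the dual billiard on the parabola $(z,z^2)$ with $\sigma_{z_0}(u)=-u/(1+f(z_0)u)$, where $u=z-z_0$. Its recurrence is
$$\frac1{z_{1}-z_0}+\frac1{z_{-1}-z_0}=-\frac{f(z_0)}2.\tag{6.1}$$
Therefore $d\theta=\exp(-\frac12\int f)\,dz$. The five conic rows correspond to
$$f=\frac{P'}P,\qquad\frac{2-2/\kappa}{z},\qquad\frac{5z-3}{2z(z-1)},\qquad\frac{4z^2}{z^3-1},\qquad\frac{7z-4}{3z(z-1)}.$$

The first is a pencil billiard. Indeed, a quadratic polynomial that restricts to $P$ on the parabola restricts to $P(z_0)+P'(z_0)u+cu^2$ on the tangent line, and $\sigma_{z_0}$ exchanges its roots. The others are the types 2a, 2b1, 2c1 and 2d of [G2].

All five have rational first integrals [G2]. They preserve $dz_0\wedge dz_1/(z_1-z_0)^2$, by (6.1). So they are linearizable by Lemma 2.1.

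**Converse for cubics.** Relation (6.1) says that $z_1=S(z_{-1})$, where $S$ is the Möbius involution fixing $z_0$ and $z_0^*=z_0-4/f(z_0)$. Projection of the cubic from $\Gamma(z_0)$ has degree two. Let $\iota$ be its deck involution.

- For $[1:z:z^3]$ and $f=4/(3z)$, we have $\iota(z)=-z_0-z$ and $z_0^*=-2z_0$.
- For $[z:z^2:z^3-1]$ and $f=4z^2/(z^3-1)$, we have $\iota(z)=1/(z_0z)$ and $z_0^*=z_0^{-2}$.

In both cases $\iota$ exchanges the fixed points of $S$, so the two involutions commute. Hence $S$ descends to a nontrivial involution of the pencil at $\Gamma(z_0)$, fixing the tangent.

The resulting projective billiard has the recurrence (6.1). It therefore has the stated Lazutkin parameter and is linearizable. Its first integral is rational in $(z_0,z_1)$, and so is an algebraic function of the chord. ∎

## 7. From invariant circles to linearization

**Proposition 7.1.** A conservative analytic dual billiard on an oval that satisfies (F) or (R) is real-analytically conjugate to $T$ near the whole diagonal.

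Algebraicity is not needed here.

### The closing property

Parametrize the oval by $\mathbb R/\mathbb Z$ and lift $F$. We claim:

**(P)** If a real orbit segment close to the diagonal satisfies $x_q=x_0+p$, with $p\in\mathbb Z\setminus\{0\}$, then it is periodic and $\det DF^q=1$ on it.

By reversal we may assume $p>0$. Under (F), the points $(x_0,x_1)$ and $(x_q,x_{q+1})$ lie on one graph, so the orbit closes.

Under (R), let $G$ be the invariant circle with $G^q=\mathrm{id}+p$. Both sides of its graph are invariant. So $x_1<G(x_0)$ would imply $x_q<x_0+p$, and similarly for the opposite inequality. Hence the orbit lies on the graph. In both cases the determinant is $1$ by conservativity.

### Normalization to finite order

By continuity, there are orbits with arbitrarily small steps and $x_q=x_0+1$. They close by (P). Summing $\log(y_{k+1}/y_k)$ along them and using (2.2) gives $\oint\alpha\,dx=0$. So the Lazutkin parameter is a global coordinate $\theta\in\mathbb R/\mathbb Z$. With $t=x_1-x_0$, we have $F=(\theta+t,\ t+O(t^4))$.

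Suppose that, for some $j\ge3$,
$$F=T+\big(A_j(\theta)t^j+O(t^{j+1}),\ B_j(\theta)t^{j+1}+O(t^{j+2})\big).$$
Summing the increments of $t$ along the same closed orbits gives $\oint B_j=0$. So there are periodic solutions of $v'=B_j$ and $u'=A_j+v$. Conjugation by $(\theta+ut^{j-1},\ t+vt^j)$ raises $j$ by one.

Thus $F-T$ can be made to vanish to any finite order at $t=0$. The width of the complex $\theta$-strip does not depend on that order.

### The inductive step

For $0<2\varepsilon<\lambda\le1$, put
$$S(\lambda,\varepsilon)=\{|\operatorname{Im}\theta|<\lambda,\ |t|<\varepsilon\},\qquad W(\lambda,\varepsilon)=S(\lambda,\varepsilon)\cap T^{-1}S(\lambda,\varepsilon).$$
Assume that $F=T+(f,g)$, where $f,g$ are holomorphic, periodic in $\theta$, real at real points, and satisfy
$$|f|,|g|\le\mu(t):=|t|^A|t/\varepsilon|^m\quad\text{on }W(\lambda,\varepsilon).\tag{7.1}$$
Assume also that the gradient of $x_0$, in the current real coordinates, is within $1/2$ of $(1,0)$.

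Below, $C$ denotes absolute constants. The integer $A$ is fixed and large compared with them, and $m\geq A$ is large. Put
$$\delta=m^{-1/2},\qquad\lambda_j=\lambda-j\delta,\qquad\varepsilon_j=\varepsilon e^{-j\delta},$$
with corresponding domains $S_j$ and $W_j$. Write $U\lesssim V$ for $|U|\le(m/|t|)^CV$.

We use two facts. First, $\mu$ changes by a bounded factor when $t$ moves by $|t|/m$. So Cauchy estimates preserve $\lesssim$. Second, $\mu\le|t|^Ae^{-\sqrt m}$ for $|t|<\varepsilon_1$. So any quantity that is $\lesssim\mu$ is much smaller than $|t|/m$.

We will obtain (7.1) with $(2m,\lambda_5,\varepsilon_5)$ in place of $(m,\lambda,\varepsilon)$. Subscripts on functions denote Fourier coefficients in $\theta$.

**(a) Resonances.** Let $\tau=p/q$ with $0<|\tau|<\varepsilon_1$, and let $n\in\{0,\pm q\}$. The fraction need not be reduced. We claim
$$|g_n(\tau)|+|2\pi i n f_n(\tau)+g_n'(\tau)|\le(mq)^C\mu(\tau)^2e^{-2\pi|n|\lambda_1}.\tag{7.2}$$

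Write $\mu=\mu(\tau)$, and fix a large absolute constant $C_1$. If $\mu\ge(mq)^{-C_1}$, then (7.2) follows from (7.1) and Cauchy's estimate.

Otherwise, consider $|\operatorname{Im}\theta|<\lambda_1$ and $|t-\tau|\le1/(10mq)$. On this set,
$$F^k=T^k+O(q^2\mu)\qquad\text{for }0\le k\le q.$$
By Rouché's theorem, the equation $\theta\circ F^q=\theta+p$ has a unique solution $t=t(\theta)$. This solution is holomorphic, and $t(\theta)=\tau+O(q\mu)$.

For real $\theta$, the function $x_q-x_0-p$ has opposite signs at $t=\tau\pm1/(10mq)$. By (P), there is a periodic point between them, and it must be $(\theta,t(\theta))$. So along $t=t(\theta)$,
$$\sum_{k=0}^{q-1}g\circ F^k=0,\qquad\prod_{k=0}^{q-1}(\det DF)\circ F^k=1.$$
These identities extend analytically to complex $\theta$.

Now replace $F^k(\theta,t(\theta))$ by $(\theta+k\tau,\tau)$. The linear part of $\det DF-1$ is $\partial_\theta f+\partial_tg-\partial_\theta g$. We find that both
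$$\sum_k g(\theta+k\tau,\tau)\quad\text{and}\quad\sum_k(\partial_\theta f+\partial_tg-\partial_\theta g)(\theta+k\tau,\tau)$$
are bounded by $(mq)^C\mu^2$. Taking Fourier coefficients proves (7.2).

In particular, $|g_0(1/q)|\le(mq)^C\mu(1/q)^2$ for all large $q$. So $g_0$ vanishes at $0$ to order at least $2A+2m-C\ge A+2m$. Schwarz's lemma then gives
$$|g_0(t)|\le|t|^A|t/\varepsilon|^{2m}.\tag{7.3}$$

**(b) Division.** Let $h\lesssim\mu$ be holomorphic on $W_j$, periodic, and of zero mean. Suppose that
$$|h_n(\tau)|\le(m|n|)^C\mu(\tau)^2e^{-2\pi|n|\lambda_j}\tag{7.4}$$
for all $n\ne0$ and all nodes $\tau\in\frac1n\mathbb Z$ with $0<|\tau|<\varepsilon_j$. We claim that
$$h=v\circ T-v+r,\qquad v\lesssim\mu\ \text{ on }S_{j+1},\qquad r\lesssim\mu^2\ \text{ on }W_{j+1}.$$

Put $\omega_n(t)=\max(1,|e^{2\pi int}|)$. Shifting the contour inside $W_j$ gives $h_n\lesssim\mu\,\omega_ne^{-2\pi|n|\lambda_j}$. Summing over the nodes, define
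$$r_n(t)=\sum_\tau h_n(\tau)\Big(\frac t\tau\Big)^{2A+2m}\frac{e^{2\pi int}-1}{2\pi in(t-\tau)}.$$
Then $r_n=h_n$ at the nodes and at $0$. The last fraction is bounded by $\omega_n$, and there are at most $2|n|$ nodes. Hence
$$|r_n(t)|\le(m|n|)^C\mu(t)^2\,\omega_n(t)\,e^{-2\pi|n|\lambda_j}.\tag{7.5}$$

The function $v_n=(h_n-r_n)/(e^{2\pi int}-1)$ is holomorphic. Its denominator satisfies
$$|e^{2\pi int}-1|\ge c\,\omega_n(t)\min\big(1,\operatorname{dist}(nt,\mathbb Z)\big).$$
Let $\varrho=\frac1{10}\min(1/|n|,|t|/m)$. If $t$ is within $\varrho$ of a node, apply the maximum principle on the circle of radius $2\varrho$ about $t$. Otherwise use the lower bound directly. In both cases,
$$v_n\lesssim|n|^C\mu\,e^{-2\pi|n|\lambda_j}\qquad\text{for }|t|<\varepsilon_{j+1}.$$

On $W_{j+1}$ we have $|e^{2\pi in\theta}|\,\omega_n\le e^{2\pi|n|\lambda_{j+1}}$. Summing over $n$ proves the claim.

We also record that, at a node,
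$$2\pi in\,v_n(\tau)=h_n'(\tau)-r_n'(\tau).\tag{7.6}$$
By (7.5) and Cauchy's estimate, $r_n'(\tau)$ obeys a bound of the form (7.4) for $|\tau|<\varepsilon_{j+1}$.

**(c) New coordinates.** By (7.2), part (b) applies to $g-g_0$ on $W_1$. It gives a function $v$ and a remainder $r^{(1)}$. By (7.2) and (7.6), part (b) then applies to $f-f_0+v$ on $W_2$. It gives a function $u$ and a remainder $r^{(2)}$.

Set $H=\mathrm{id}+(u,\,v-f_0)$. This map is real at real points, and
$$F\circ H-H\circ T=(r^{(2)},\ r^{(1)}+g_0)+\big[(f,g)\circ H-(f,g)\big].$$
On $S_4$, the map $H-\mathrm{id}$ and its first derivatives are $\lesssim\mu$. So $H^{-1}FH$ is defined on $W_5$, and the bracket is $\lesssim\mu^2$ there. Together with (7.3), this gives on $W_5$
$$|H^{-1}FH-T|\le m^C|t|^A|t/\varepsilon|^{2m}=m^Ce^{-10\sqrt m}\,|t|^A|t/\varepsilon_5|^{2m}\le|t|^A|t/\varepsilon_5|^{2m}.$$
This completes the inductive step.

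### Convergence

Fix the initial strip width $\lambda$. Take $m$ large, with $5\sum_{i\ge0}(2^im)^{-1/2}<\lambda/2$. Normalize $F$ to order $A+m+1$. Then choose $\varepsilon<\lambda/4$ so small that (7.1) holds and the gradient of $x_0$ is within $1/4$ of $(1,0)$.

The $i$-th change of coordinates is within $\exp(-\frac12\sqrt{2^im})$ of the identity in $C^1$. So the gradient condition persists, and the compositions converge on a fixed complex neighbourhood of the circle $t=0$. The limit conjugates $F$ to $T$. ∎

## 8. Proofs of Theorem A and Corollary C

**Proof of Theorem A.** By Proposition 7.1 the billiard is linearizable, so Theorem B applies and $\Sigma=\mathbb{CP}^1$. Complex conjugation acts on $\Sigma$, and its fixed circle is the oval.

The Lazutkin parameter is regular along the oval. Hence the cone points and punctures come in conjugate pairs of equal order. Only the types $(2,2,2,2)$ and $(\infty,\infty)$ allow this. So the curve is a conic, and $d\theta=dz/\sqrt{P(z)}$ with $P$ real, up to a constant factor. This is the billiard of a real pencil.

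In linearizing coordinates, $t$ is the rotation number. So the invariant circles near $\gamma$ are exactly the levels of $t$. The conics of the pencil near $\gamma$ are invariant circles and fill a neighbourhood. They are therefore these levels. ∎

**Proof of Corollary C.** The classical billiards preserve an analytic area form, so part 1 follows from Theorem A. Part 3 follows from Lemma 2.1, the invariant form of (6.1), and Theorem B.

For part 2, Lemma 2.1 and Theorem B leave only the two cubics to exclude. Each classical billiard has an associated quadratic form $\mathcal A$ on $\mathbb R^3$. For inner billiards it is the dual metric form. For outer billiards it is the absolute, which in the Euclidean case is the double line at infinity. If a lift of $\gamma$ is normalized by $\mathcal A(\gamma)=\pm1$, the involution is
$$\gamma+u\gamma'\mapsto\gamma-u\gamma'.$$

Put $\mathcal W=\det(\gamma,\gamma',\gamma'')$. The tangents at $z$ and $z+h$ meet at
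$$u=\frac h2+\frac{\mathcal W'}{12\,\mathcal W}h^2+O(h^3).$$
Hence $\alpha=-\mathcal W'/(3\mathcal W)$. For an arbitrary lift this gives, up to a constant factor,
$$d\theta=\mathcal W^{1/3}\mathcal A(\gamma)^{-1/2}dz.$$

At a flex of either cubic $\Gamma$, the dual curve $\gamma$ has an ordinary cusp, so $\mathcal W$ has order $2$. If $\mathcal A(\gamma)$ has order $\nu$ there, then $d\theta/dz$ has exponent $2/3-\nu/2$. The table requires the exponent $-2/3$. This forces $\nu=8/3$, which is not an integer. ∎
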